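\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newcommand{\define}{\textbf}
\renewcommand{\setminus}{\smallsetminus}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathsf{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\ee}{\epsilon}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem~A}
\newtheorem*{thmB}{Theorem~B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Singular loci of symplectic Schubert varieties]{Essential sets and singular loci\\ of symplectic Schubert varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

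\begin{abstract}
We characterize the irreducible components of the singular locus of every Schubert variety in the symplectic flag variety, and we determine the singularity along each one. Components are recognized by a graph built from the essential set of a signed permutation. The transverse singularity is the cone over a Segre variety, over the product of a projective space with an even-dimensional quadric, or over a scroll.
\end{abstract}

\maketitle

\section*{Introduction}

The singular locus of a Schubert variety $X_w$ is a union of smaller Schubert varieties $X_v$. Which $v$ index its irreducible components, and what does $X_w$ look like at a general point of a component? For the flag variety of $GL_n$, the first question was answered by Billey and Warrington, Cortez, Kassel, Lascoux and Reutenauer, and Manivel \cite{bw,cortez,klr,man1}. The second was answered by Cortez and Manivel \cite{cortez,man2}: one sees only cones of rank-one matrices and cones over even-dimensional quadrics. The purpose of this article is to answer both questions for the symplectic group.

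In type C there are formulas for tangent spaces and pattern criteria for smoothness (see \cite{bl}). The singular locus of any given $X_w$ can be computed by the methods of Kumar \cite{kumar} or of Carrell and Kuttler \cite{ck}. The closest earlier work is by Brion and Polo \cite{bp}, who identified the transverse singularity under hypotheses which hold in cominuscule spaces such as the Lagrangian Grassmannian. To our knowledge, the classification for arbitrary signed permutations has remained open; see \cite{bl,wy} for surveys of the problem.

Write $\QQ^m$ for a smooth quadric of dimension $m$.

\begin{thmA}[Theorem~\ref{t.germ}]
Let $X_v$ be an irreducible component of the singular locus of $X_w\subseteq Sp_{2n}/B$. Near a general point of $X_v$, the variety $X_w$ is analytically the product of an affine space with the cone over one of the following:
\begin{enumerate}
\item[(a)] $\PP^\kappa\times\PP^\nu$, with $\kappa,\nu\geq1$;
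\item[(b)] $\PP^\kappa\times\QQ^{2\nu}$, with $\kappa\geq0$ and $\nu\geq1$;
\item[(c)] the scroll $\PP(\OO(1)^{\oplus\nu}\oplus\OO(2))$ over $\PP^\kappa$, with $\kappa\geq1$ and $\nu\geq0$.
\end{enumerate}
The products are embedded by $\OO(1,1)$, and the scroll by its tautological line bundle. Every one of these cones occurs.
\end{thmA}

Passing to inverse images, the same list serves for all symplectic partial flag varieties. The theorem also gives the multiplicity and the Kazhdan--Lusztig polynomial along each component (Corollary~\ref{c.invariants}).

In Anderson's treatment of essential sets for signed permutations \cite{anderson}, $X_w$ is cut out by rank conditions placed at a centrally symmetric set of positions in the permutation matrix, and a condition is identified with its reflection. We use this picture locally. Given $v\leq w$, the essential conditions that hold with equality at $v$ determine a graph $\Gamma(v,w)$, whose edges index a basis of the tangent space. These conditions, together with those exceeded by exactly one, also determine which pairs of edges {\em clash}, that is, appear together in a quadratic equation.

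\begin{thmB}[Theorem~\ref{t.components}]
The variety $X_v$ is a component of the singular locus of $X_w$ if and only if $\Gamma(v,w)$, with its clashes, is one of the four models of \S\ref{ss.models}, and $\ell(w)-\ell(v)$ is the dimension of that model.
\end{thmB}

The main difficulty is that a configuration of dots may overlap its own reflection in many ways. Instead of listing the overlaps, we single out the westernmost relevant dot. It defines a $\C^*$-action on the transverse slice, and the slice is largely determined by the normal bundle of the fixed locus. We compute this bundle by comparing limits of tangent spaces along invariant curves. These limits are the Peterson translates of \cite{ck}. Recovering a variety from a $\C^*$-action with two fixed components is in the spirit of \cite{orsw}, and the rectangle pictures go back to \cite{bw}.

Theorem~B is a condition on the diagram of the pair $(v,w)$; we have not converted it to a list of patterns in one-line notation. The orthogonal groups are not treated here.

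\medskip
\noindent
{\it Notation.}
We work over $\C$. A bar denotes a negative sign. A signed permutation $w\in W_n$ permutes $\{\pm1,\ldots,\pm n\}$, commutes with negation, and is written $w(1)\cdots w(n)$. Its length satisfies $2\ell(w)=\mathrm{inv}(w)+\mathrm{neg}(w)$, where $\mathrm{inv}$ counts inversions in $S_{2n}$ and $\mathrm{neg}$ counts the $i>0$ with $w(i)<0$. Our $X_w$ has dimension $\ell(w)$, so it corresponds to $\Omega_{ww_\circ}$ in \cite{anderson}.

For points $p=(p_1,p_2)$ and $q=(q_1,q_2)$ of the plane, $p<q$ means $p_1<q_1$ and $p_2<q_2$. We then say $p$ is southwest (SW) of $q$, and we use the other compass directions accordingly. A point $p<0$ is called \define{negative}.

\section{Defining the tangent graph}\label{s.graph}

\subsection{Essential points}
The \define{dots} of $v\in W_n$ are the $2n$ points $(i,v(i))$. They are permuted by $p\mapsto\bar p=-p$. A \define{grid point} is a point with both coordinates in $\{0,\pm\frac32,\pm\frac52,\ldots,\pm(n-\frac12)\}$. For dots $p<q$, the rectangle $R(p,q)$ is the set of grid points $P$ with $p<P<q$.

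Let $r_v(P)$ be the number of dots of $v$ that are SW of $P$. Then $v\leq w$ if and only if
\[
 d(P):=r_v(P)-r_w(P)\geq0\quad\text{for all }P.
\]
Note that $d(\bar P)=d(P)$. Fix $v\leq w$, and call $P$ \define{tight} if $d(P)=0$.

A grid point $P$ is \define{essential} for $w$ if the dots of $w$ in the column just west of $P$ and in the row just south of $P$ are SW of $P$, while those in the column just east and the row just north are NE of $P$. Up to orientation, these are the essential positions of the $2n\times2n$ matrix \cite{fulton}. They form a centrally symmetric set, as in \cite[Lemma~1.1]{anderson}. From now on, ``dot'' means a dot of $v$.

\subsection{Local equations}
Index a basis $e_p$ of $\C^{2n}$ by the dots, so that the only nonzero symplectic pairings are $\langle e_p,e_{\bar p}\rangle=\sigma_p=\pm1$. Ordering the basis from south to north gives the reference flag, and ordering it from west to east gives the point $vB$. The group $U$ of symplectic maps
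\[
 g\colon e_p\mapsto e_p+\sum_{q>p}g_{pq}e_q
\]
acts simply transitively on the opposite cell through $vB$, and we identify the two. The \define{slice} is $N=N(v,w)=X_w\cap U$.

It is standard that $N$ is irreducible and normal, of dimension $\ell(w)-\ell(v)$, and that $X_w$ is locally $\C^{\ell(v)}\times N$ near $vB$ (see \cite{bl,bp}). Thus $X_v$ is a component of the singular locus exactly when the origin is the only singular point of $N$.

Write $g=\exp X$ and $x_{pq}=\sigma_qX_{p\bar q}$. Then $x_{pq}=x_{qp}$, and the $x_{pq}$ with $p+q<0$ are coordinates on $U$. The maximal torus $T$ acts on $x_{pq}$ with weight $\ee_p+\ee_q$, where $\ee_{\bar p}=-\ee_p$. We identify the unordered pair $pq$ with this weight.

Three facts about these weights will be used often. Each has \define{norm} $2$, meaning that the absolute values of its coordinates sum to $2$. No two are proportional. The functional $\ee_p\mapsto-p_1$ is positive on all of them. It follows that the $T$-stable curves in $U$ are the coordinate axes, and that any closed $T$-stable subset containing a nonzero point contains an axis.

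A grid point $P$ divides the dots into four quadrants. Let $S_P$ be the Schur complement
\[
 S_P=g_{SW,NE}-g_{SW,NW}\,g_{NW,NW}^{-1}\,g_{NW,NE}.
\]
For $p<P<\bar q$, its $(p,\bar q)$ entry has weight $\ee_p+\ee_q$. Expanding the exponential gives
\begin{equation}\label{e.entry}
 \sigma_qS_P(p,\bar q)=x_{pq}+\frac12\sum_{p<m<\bar q}\theta_m(P)\,\sigma_{\bar m}\,x_{p\bar m}x_{mq}+\cdots,
\end{equation}
where $\theta_m(P)=-1$ if $m$ is NW of $P$, and $\theta_m(P)=1$ otherwise.

\begin{lemma}\label{l.ideal}
For every $P$, the generic rank of $S_P$ on $N$ is $d(P)$. The ideal of $N$ is generated by the minors of size $d(P)+1$ of the matrices $S_P$, for $P$ essential.
\end{lemma}

\begin{proof}
Intersect the span of the $ge_p$ with $p$ west of $P$, and the span of the $e_p$ with $p$ south of $P$. The result has dimension $r_v(P)-\rk S_P$, and on the open cell of $X_w$ this dimension is $r_w(P)$. The essential minors define the Schubert variety of $w$ in the flag variety of $GL_{2n}$ as a scheme \cite[\S3]{fulton}. Its scheme-theoretic intersection with $Sp_{2n}/B$ is $X_w$ \cite[Proposition~6.1.1.2]{lr}.
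\end{proof}

\subsection{Edges and clashes}
Say that $P$ \define{separates} $m$ from $\bar m$ if one of them is NW of $P$ and the other is SE of $P$. In this case neither $m$ nor $\bar m$ is negative.

\begin{definition}
The \define{tangent graph} $\Gamma=\Gamma(v,w)$ has the dots as vertices. It has an edge $pq$ (a loop, if $p=q$) whenever $p<\bar q$ and $R(p,\bar q)$ contains no tight essential point. Two edges \define{clash} if they can be written in one of the following ways:
\begin{enumerate}
\item $pq$ and $p'q'$, where $p\neq p'$, $q\neq q'$, and some essential $P$ with $d(P)=1$ satisfies $p,p'<P<\bar q,\bar q'$;
\item $p\bar m$ and $mq$, where $p\neq q$ and $R(p,\bar q)$ contains two tight essential points, with $m$ NW of one and SE of the other;
\item $p\bar m$ and $pm$, where $R(p,\bar p)$ contains two tight essential points, exactly one of which separates $m$ from $\bar m$.
\end{enumerate}
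\end{definition}

By Lemma~\ref{l.ideal} and \eqref{e.entry}, the edges index coordinates on the tangent space $\C^\Gamma$ of $N$ at the origin. (This is Lakshmibai's description of the tangent space; see \cite{bl}.) In particular, the rectangle of an edge contains no tight point at all, essential or not.

For each non-edge $pq$ with $p+q<0$, choose one tight essential point in $R(p,\bar q)$, and use the corresponding entry \eqref{e.entry} to eliminate $x_{pq}$. This embeds $N$ equivariantly in $\C^\Gamma$, and we regard all functions as polynomials on $\C^\Gamma$. The quadratic terms of the equations of $N$ are then spanned by
\begin{gather}
 x_{pq}x_{p'q'}-x_{pq'}x_{p'q},\label{e.minor}\\
 \sum_m\bigl(\theta_m(P)-\theta_m(P')\bigr)\sigma_{\bar m}\,x_{p\bar m}x_{mq}.\label{e.diff}
\end{gather}
Here \eqref{e.minor} comes from an essential point as in (1), \eqref{e.diff} comes from tight essential points $P,P'\in R(p,\bar q)$, and non-edge variables are set to zero. (Using $R(q,\bar p)$ and the reflected points gives the same quadrics.)

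Two terms of \eqref{e.diff} involve the same monomial only when $p=q$ and the indices are $m$ and $\bar m$. Hence \emph{two edges clash exactly when the product of their variables occurs in the quadratic term of some equation of $N$}. Also, the nonzero numbers $\theta_m(P)-\theta_m(P')$ in \eqref{e.diff} are all equal, since the sign of each is determined by which of $P,P'$ lies further west.

Call an edge a \define{line} if its coordinate axis lies in $N$. On the axis of $pq$, the only entries of $S_P$ that can be nonzero are $(p,\bar q)$ and $(q,\bar p)$. So loops are lines, and an edge fails to be a line exactly when it clashes with itself. The two ends of such an edge are negative.

\begin{lemma}\label{l.loops}
Let $pq$ be an edge joining distinct negative dots. If $p<q$, then $qq$ is an edge. If $p$ and $q$ are incomparable, then $pp$ and $qq$ are edges. Consequently, if $\Gamma$ has no loops, then every edge is a line, and $\Gamma$ contains no complete graph $K_4$.
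\end{lemma}

\begin{proof}
In the first case $R(q,\bar q)\subseteq R(p,\bar q)$. In the second, both $R(p,\bar p)$ and $R(q,\bar q)$ are covered by $R(p,\bar q)\cup R(q,\bar p)$. Finally, among four dots whose pairwise sums are negative, at most one has $p_1>0$ and at most one has $p_2>0$. So two of them are negative.
\end{proof}

\section{Components of the singular locus}\label{s.main}

\subsection{Four models}\label{ss.models}
Each model consists of a list of all the edges of $\Gamma$, a cone in $\C^\Gamma$, and a clash relation.

\begin{enumerate}
\item[(I)] The edges are the entries of a matrix with at least two rows and two columns. The rows are indexed by a set $K$ of dots, and there is a column $(kl)_{k\in K}$ for each $l$ in a set $L$. If $K=\{k,k'\}$, there may be further columns $(\bar k'l,\;\bar kl)$, for $l$ in a set $L'$. All entries are distinct. The cone consists of the matrices of rank at most one. Two edges clash when they occupy positions in different rows and different columns. The dimension is $\#\text{rows}+\#\text{columns}-1$.

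\smallskip
\item[(II)] This is the same as (I), except that $K\subseteq L$, and the entries are distinct apart from the symmetry of the $K\times K$ block. The dimension is $\#\text{columns}$.

\smallskip
\item[(III)] There are dots $a,b$ and a set $A$ of at least three dots such that the edges are $aj$ and $b\bar\jmath$ for $j\in A$, all distinct. The cone is defined by $\sum_j x_{aj}x_{b\bar\jmath}=0$, and the clashes are between $aj$ and $b\bar\jmath$. The dimension is $2|A|-1$.

\smallskip
\item[(IV)] The edges are $kj$ for $k\in K$ and $j\in A$. Here $A=\bar A$, $|A|\geq4$, and $K$ is nonempty and disjoint from $A$. The cone consists of the matrices $(x_{kj})$ of rank at most one whose rows satisfy $\sum_j x_{kj}x_{k\bar\jmath}=0$. Edges $kj$ and $k'j'$ clash when $j'=\bar\jmath$, or when $k\neq k'$ and $j\neq j'$. The dimension is $|K|+|A|-2$.
\end{enumerate}

In the notation of Theorem~A, model (I) gives the cone over (a), model (II) the cone over (c), and models (III) and (IV) the cone over (b). Each of these cones has a prime ideal, generated by quadrics.

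\begin{theorem}\label{t.cone}
Suppose the origin is the only singular point of $N$. Then $\Gamma$ is one of the models (I)--(IV). After rescaling the coordinates, the tangent cone of $N$ is the cone of that model, as a scheme.
\end{theorem}

We defer the proof to \S\ref{s.proof}, and first derive the statements of the introduction.

\subsection{Consequences}

\begin{theorem}\label{t.components}
For $v\leq w$ in $W_n$, put $\delta=\ell(w)-\ell(v)$. The following are equivalent.
\begin{enumerate}
\item $X_v$ is an irreducible component of the singular locus of $X_w$.
\item $\Gamma(v,w)$, with its clashes, is one of the models (I)--(IV), and the dimension of that model is $\delta$.
\item $\Gamma(v,w)$ has more than $\delta$ edges, and for every line $t$, exactly $\delta$ edges do not clash with $t$.
\end{enumerate}
\end{theorem}

\begin{proof}
Theorem~\ref{t.cone} shows that (1) implies (2), and (2) implies (3) by counting in each model.

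Assume (3). Then $N$ is singular at the origin. Fix a line $t$. For each edge $\beta$ clashing with $t$, there is an equation of weight $t+\beta$ containing $x_tx_\beta$. Along the axis of $t$, its differential is a nonzero multiple of $x_t\,dx_\beta$, plus terms in $dx_{\beta-it}$ with $i>0$. These differentials are independent, so $N$ is smooth along the punctured axis. The singular locus of $N$ therefore contains no axis, so it is the origin.
\end{proof}

\begin{example}
Let $w=\bar3\;\bar2\;\bar1$ and $v=\bar1\;2\;3$. The dots are $a=(-3,-3)$, $b=(-2,-2)$, $m=(-1,1)$, and their negatives. The essential points are $\pm(-\frac52,\frac32)$ and $\pm(-\frac32,\frac52)$, and all four are tight. The edges are $a\bar b$, $am$, $a\bar m$, $bb$, $b\bar m$, $bm$. The two tight points in $R(b,\bar a)$ lie on opposite sides of $m,\bar m,\bar b$, giving three clashes. This is model (III) with $A=\{\bar b,m,\bar m\}$, and $\delta=5$. So $X_v$ is a component, with transverse singularity the cone over $\QQ^4$.
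\end{example}

\begin{theorem}\label{t.germ}
If $X_v$ is a component of the singular locus of $X_w$, then the germ of $N$ at the origin is analytically isomorphic to the germ of the cone over one of the varieties (a), (b), (c). Each of these cones occurs.
\end{theorem}

\begin{proof}
By Theorem~\ref{t.cone}, the blow-up of $N$ at the origin is smooth, and its exceptional divisor $Z$ is one of (a), (b), (c), with conormal bundle $\OO_Z(1)$. Grauert's theorem \cite[\S4, Satz~7 and its corollary]{grauert} says that a neighborhood of $Z$ is isomorphic to a neighborhood of the zero section in the normal bundle, provided
\[
 H^1(Z,\OO_Z(i))=H^1(Z,T_Z(i))=0\quad\text{for all }i\geq1.
\]
In cases (a) and (b), this follows from the K\"unneth formula and the cohomology of projective spaces and quadrics. In case (c), $Z$ is toric, and $-K_Z=(\nu+1)(\OO_Z(1)-H)+\kappa H$ is ample, where $H$ is the hyperplane class of $\PP^\kappa$. Since $T_Z=\Omega_Z^{\dim Z-1}(-K_Z)$, Bott's vanishing theorem for toric varieties \cite[Theorem~9.3.1]{cls} applies. Both germs are normal, so contracting $Z$ gives the isomorphism.

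For existence, note that a subset of $U$ defined by bounds on the ranks of matrices $S_P$ is a union of slices. If it is irreducible, it is a slice. Case (a) already occurs for $S_n\subset W_n$ \cite{man2}.

For (c), put $k=\kappa+1$ and $n=k+\nu$, and let $v=\overline{k+1}\cdots\bar n\;\,k\cdots1$. Take $P=(-\nu-\frac12,0)$, or $P=(0,0)$ if $\nu=0$. Then $S_P$ identifies $U$ with the space of $k\times n$ matrices having a symmetric $k\times k$ block, up to signs and the order of columns. Impose $\rk S_P\leq1$.

For (b), put $h=\nu+1$ and $n=h+\kappa+1$, and let $v=\bar1\cdots\bar h\;\,n\cdots(h+1)$. Impose rank at most one at $(-h-\frac12,-h-\frac12)$, and rank zero at $(0,0)$ and $(-h-\frac12,h+\frac12)$. Let $K$ be the set of negative dots and $A=\{(i,-i)\}_{0<|i|\leq h}$. The conditions say that $x_{kk'}=0$ for $k,k'\in K$, and that $(x_{kj})$ lies in the cone of model (IV), up to signs.
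\end{proof}

The multiplicity of the cone over a smooth $Z$ is the degree of $Z$, and its local intersection cohomology is the primitive cohomology of $Z$. This gives the following.

\begin{corollary}\label{c.invariants}
Along a component $X_v$ of the singular locus of $X_w$, the generic multiplicity and the Kazhdan--Lusztig polynomial are:
\begin{center}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|c||c|c|}\hline
 & multiplicity & $P_{v,w}(q)$\\ \hline
{\rm(a)} & $\binom{\kappa+\nu}{\kappa}$ & $1+q+\cdots+q^{\min(\kappa,\nu)}$\\ \hline
{\rm(b)} & $2\binom{\kappa+2\nu}{\kappa}$ & $(1+q+\cdots+q^{\min(\kappa,2\nu)})+q^\nu$\\ \hline
{\rm(c)} & $\sum_{i=0}^\kappa\binom{\kappa+\nu}{i}$ & $1+q+\cdots+q^{\min(\kappa,\nu)}$\\ \hline
\end{tabular}
\end{center}
In particular, $X_w$ is rationally smooth at a general point of $X_v$ if and only if the transverse singularity is $\C^{\kappa+1}/\{\pm1\}$.
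\end{corollary}

\section{Proof of Theorem~\ref{t.cone}}\label{s.proof}

Throughout this section, the origin is the only singular point of $N\subset\C^\Gamma$.

\subsection{Two lemmas on tangent spaces}
Let $t$ be a line. As $y$ tends to the origin along its axis, $T_yN$ tends to a $T$-stable subspace of $\C^\Gamma$. This limit is spanned by a set $\tau(t)$ of $\dim N$ edges.

\begin{lemma}\label{l.exchange}
Let $\Sigma\subset N$ be a $T$-stable surface, equivariantly isomorphic to $\C^2$, whose axes are the lines $s$ and $t$. There is a bijection $\beta\mapsto\beta'$ from $\tau(t)$ to $\tau(s)$, fixing $s$ and $t$, such that for each $\beta$, either $\beta'=\beta$ or
\[
 \beta'-\beta=\mu s-\mu't\quad\text{for some positive integers }\mu,\mu'.
\]
\end{lemma}

\begin{proof}
Let $M$ be the kernel of the Jacobian matrix of $N$, taken over $\C[\Sigma]=\C[x_s,x_t]$. It is a second syzygy, hence free, and away from the origin its fibers are the spaces $T_yN$. Grade it by giving $x_s^ix_t^j\partial_\beta$ the weight $\beta-is-jt$.

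The values at the origin of elements of $M$ span a coordinate subspace. Its set of edges $\Phi$ contains $s$ and $t$, and lies in both $\tau(s)$ and $\tau(t)$. By elimination, $M$ has a homogeneous basis consisting of elements with value $\partial_\beta$ at the origin, for $\beta\in\Phi$, together with elements $b_1,b_2,\ldots$ that vanish at the origin and have no $\partial_\beta$-component for $\beta\in\Phi$. Let $\gamma_i$ be the weight of $b_i$.

On the axis of $t$, the minor of $(b_i)$ on the columns $\tau(t)\setminus\Phi$ is nonzero. A nonzero term of this minor lists $\tau(t)\setminus\Phi$ as $\gamma_i+\mu'_it$, with $\mu_i'>0$. In the same way, $\tau(s)\setminus\Phi$ is listed as $\gamma_i+\mu_is$, with $\mu_i>0$. Match these lists, and fix $\Phi$.
\end{proof}

The second lemma holds because the tangent cone at a smooth point is the tangent space.

\begin{lemma}\label{l.hessian}
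If $f$ vanishes on $N$, and $df=0$ at $y\in N\setminus0$, then the quadratic term of $f$ at $y$ vanishes on $T_yN$. In particular, this applies to a $2\times2$ minor of $S_P$ when $d(P)=1$ and $S_P(y)=0$.
\end{lemma}

\subsection{The westernmost dot}\label{ss.dot}
Let $a$ be the westernmost dot such that $a$ or $\bar a$ lies on an edge. An edge $\bar aq$ would have $q<a$, so no edge contains $\bar a$. Let $A$ be the set of neighbors of $a$ other than $a$ itself, and put $\xi_j=x_{aj}$ for $j\in A$.

Define the \define{degree} of an edge to be the number of its ends equal to $a$. This grading comes from a one-parameter subgroup $\lambda$ of $T$. Let $N_0\subset N$ be the fixed locus, and let $\rho\colon N\to N_0$ be the projection to the coordinates of degree zero. Then $N_0$ is irreducible and normal, since its coordinate ring is the ring of invariants. By the Bia\l ynicki-Birula theorem \cite{bb}, $N_0\setminus0$ is smooth, and $\rho$ is an affine space bundle over it. Let $F$ be the scheme $\rho^{-1}(0)$.

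When the coordinates of degree zero vanish, the nonzero entries of $S_P$ lie in row $a$ and column $\bar a$, and \eqref{e.entry} has no further terms. So the ideal of $F$ is generated by two kinds of quadrics.
\begin{enumerate}
\item[(M)] The monomials $\xi_j\xi_k$, where $a,k<P<\bar a,\bar\jmath$ for some $P$ with $d(P)=1$. Up to sign, this is the restriction of the minor of $S_P$ in rows $a,k$ and columns $\bar a,\bar\jmath$. Replacing $P$ by $\bar P$ interchanges $j$ and $k$.
\item[(Q)] Quadrics $\sum c_m\xi_m\xi_{\bar m}$. For $m,\bar m\in A$, the product $\xi_m\xi_{\bar m}$ occurs in one of these exactly when some, but not all, of the tight points of $R(a,\bar a)$ separate $m$ from $\bar m$.
\end{enumerate}

\subsection{The case of a loop}
Suppose $aa$ is an edge. Put $z=x_{aa}$ and $R=R(a,\bar a)$. There are no quadrics (Q). We show that $N$ is of model (II), in four steps.

\smallskip
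\noindent{\it Step 1: $\dim N=|A|+1$.}
Let $y\neq0$ lie on the $z$-axis. Then $T_yF$ contains all $|A|+1$ directions of positive degree. The involution $\lambda(-1)$ has fixed locus $N\cap\{\xi=0\}$, which is smooth at $y$. If $\dim N>|A|+1$, this locus has dimension at least two at $y$, so it contains a point with $z\neq0$ and $\rho\neq0$.

The $\lambda$-orbit of that point shows that the normal bundle of $N_0\setminus0$ contains the direction $\partial_z$ at one point, and hence at all points. Every fiber of $\rho$ over $N_0\setminus0$ is then the product of a linear subspace of $\C^A$ with the $z$-axis. So $N$ is invariant under translation in $z$, and the origin cannot be its only singular point. This proves the claim.

\smallskip
\noindent{\it Step 2: the edges of degree zero are the $pq$ with $p,q\in A$ and $p+q<0$.}
By Step~1, $z$ and the $\xi_j$ are local coordinates along the punctured $z$-axis. If $pq$ is an edge of degree zero, expand the nonzero function $x_{pq}$ as a series in the $\xi_j$ and $z^{\pm1}$. Comparing weights gives $p,q\in A$. Conversely, if $p,q\in A$ and $p+q<0$, then $R(p,\bar q)\subseteq R(a,\bar q)\cup R(p,\bar a)$, so $pq$ is an edge.

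\smallskip
\noindent{\it Step 3: $d=1$ on $R$.}
Write $A=A'\sqcup A''$, where $A'$ is the set of all dots between $a$ and $\bar a$. The dots of $A''$ are south of $a$. Let $u\in W_n$ be obtained from $v$ by replacing $\pm a$ with $\pm a'$, where $a'=(a_1,-a_2)$. Then $r_v-r_u$ is the indicator function of $R$, so $v<u\leq w$. Also $\ell(u)=\ell(v)+1+|A'|$.

Thus $N(u,w)$ is smooth of dimension $|A''|$. The pairs $a'j$ with $j\in A''$ are edges of $\Gamma(u,w)$, since $R(a',\bar\jmath)\subseteq R(a,\bar\jmath)\setminus R$. So they are all of its edges. For $P\in R$, the dot $a'$ is NW of $P$, so no entry of $S_P$ has a weight involving $\ee_{a'}$. Hence $S_P$ vanishes on $N(u,w)$. By Lemma~\ref{l.ideal}, $r_u(P)=r_w(P)$, as required.

\smallskip
\noindent{\it Step 4: if $j\in A$ is not negative, and $pq$ is an edge of degree zero, then $j+p<0$ or $j+q<0$.}
Suppose not, and choose $P\in R\cap R(p,\bar q)$. Each monomial $\xi_k\xi_l$ in (M) has $k+l<0$. So $aj$ is a line, and along it the tangent space of $F$ contains the directions $ap$ and $aq$. Neither $j<P$ nor $P<\bar\jmath$ holds, so $S_P$ vanishes on this line. By Step~3, $S_P$ has a minor that vanishes on $N$ and restricts to $\pm\xi_p\xi_q$. This contradicts Lemma~\ref{l.hessian}.

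\smallskip
Let $K'$ be the set of negative dots in $A$. If $p\in K'\cap A'$, then Step~4 fails for $j=\bar p$ and the loop $pp$. So $K'\subseteq A''$. By Steps 2 and 4, each dot of $K'$ is joined to every dot of $A$.

Suppose $pq$ is an edge of degree zero with neither end in $K'$, say with $p_1<0$. Then $p\in A'$, and Step~4 with $j=\bar p$ gives $q-p<0$. Adding $q+p<0$ shows $q\in K'$, a contradiction.

So the edges are exactly the $kl$ with $k\in K=K'\cup\{a\}$ and $l\in L=A\cup\{a\}$. Since $N$ is singular, Step~1 shows that $K'\neq\emptyset$. There is a grid point $P$ with $K<P<\bar L$; it lies in $R$, so $d(P)=1$. The tangent cone therefore satisfies the $2\times2$ minors of $(x_{kl})$. These generate a prime ideal of dimension $|L|=\dim N$, so they define the tangent cone. This is model (II).

\subsection{The fiber over the origin}
For the rest of the proof, $aa$ is not an edge, so $N\subseteq N_0\times\C^A$. If $N_0\neq0$, then over $N_0\setminus0$ the variety $N$ is a vector subbundle $\EE$ of the trivial bundle $\C^A$, of some rank $r\geq1$. The quotient $\PP N=(N\setminus N_0)/\lambda$ is smooth, and it is projective over $N_0$. Its fiber $Y=\PP(F)$ over the origin is connected, by Zariski's theorem.

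Split the sets $\tau$ according to degree. For a line $t$ of degree zero, and for a line $aj$, write
\[
 \tau(t)=\tau_0(t)\cup\{ak\,|\,k\in I(t)\},\qquad
 \tau(aj)=\Lambda_j\cup\{ak\,|\,k\in B_j\}.
\]
Thus $I(t)$ indexes the limit of $\EE$ along $t$, and $|I(t)|=r$. For $y\neq0$ on the line $aj$, taking the limit by means of $\lambda$ shows that $B_j$ indexes $T_yF$ and $\Lambda_j$ indexes $d\rho(T_yN)$.

\begin{lemma}\label{l.rules}\leavevmode
\begin{enumerate}
\item If $j\in I(t)$, then $aj$ is a line. For any line $aj$, the set $\Lambda_j$ consists of the lines $t$ of degree zero with $j\in I(t)$.
\item Let $j\in I(t)$. Then $I(t)\subseteq B_j$ and $\Lambda_j\subseteq\tau_0(t)$. For each $k\in B_j\setminus I(t)$, there is an edge
\[
 \mu t+\ee_k-\ee_j\in\tau_0(t)\setminus\Lambda_j,\qquad\mu\geq1.
\]
Consequently $j$ or $\bar k$ is an end of $t$. Moreover $\mu=1$, unless this edge is a loop.
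\item Suppose $j\neq k$, the plane spanned by $aj$ and $ak$ lies in $F$, and $\bar\jmath\in B_k\setminus B_j$. Then either $\bar k\in B_j\setminus B_k$, or the loop $\bar k\bar k$ lies in $\Lambda_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $j\in I(t)$. The bundle $\EE$ extends over the whole axis of $t$, and there it has a homogeneous section whose value at the origin is the $j$th basis vector. This section sweeps out a surface as in Lemma~\ref{l.exchange}, with $s=aj$. So $aj$ is a line and $t\in\Lambda_j$.

Any edge moved by the resulting bijection gains degree. So it has degree zero, its image has degree one, and the coefficient of $s$ is $1$. This gives the inclusions and the displayed edge in (2). That edge has norm $2$, so cancellation must occur, and $j$ or $\bar k$ is an end of $t$. If $\mu\geq2$, then $\mu=2$ and both $\ee_k$ and $-\ee_j$ cancel. Since the result is not $t$, it is a loop.

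To finish (1), let $\beta\in\Lambda_j$. Let $T'$ be the identity component of the common kernel of $\beta$ and $aj$. The fixed locus $N^{T'}$ is smooth along the line $aj$, and $x_\beta$ is not identically zero on the component containing this line. No other coordinate of degree zero is $T'$-invariant, so $\rho$ maps this component onto the axis of $\beta$. Hence $\beta$ is a line, and the line $aj$ lies in the closure of the restriction of $\EE$ to it. That is, $j\in I(\beta)$.

For (3), apply Lemma~\ref{l.exchange} to the plane. Suppose $ai\in\tau(ak)$ is the image of a different edge $\beta\in\tau(aj)$; then $i\neq k$. If $\beta=ah$, then $\ee_i-\ee_h=\mu(\ee_k-\ee_j)$, which forces $i=\bar\jmath$ and $h=\bar k$. If $\beta$ has degree zero, then $\beta=\ee_i+\mu\ee_j-(\mu+1)\ee_k$, which forces $i=\bar\jmath$ and $\beta=\bar k\bar k$. So $a\bar\jmath$ is the image of $a\bar k$ or of $\bar k\bar k$, and all other edges of degree one in $\tau(ak)$ are fixed. In the first case, this last fact gives $\bar k\notin B_k$.
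\end{proof}

\begin{lemma}\label{l.fiber}
Either $F=\C^A$, or $F$ is defined by one nondegenerate quadric of the form (Q). In the second case, $A=\bar A$, $|A|\geq4$, and no dot of $A$ is negative.
\end{lemma}

\begin{proof}
We first show that there are no monomials (M). Suppose $\xi_j\xi_k$ is one, coming from a point $P$. Then $a$ is negative. Since $aa$ is not an edge, Lemma~\ref{l.loops} gives
\begin{equation}\label{e.west}
 i\in A\ \text{ and }\ i_1<0\quad\Longrightarrow\quad a<i.
\end{equation}
As $j+k<0$, we may assume $k_1<0$. Put $l=\bar\jmath$, so that $a<k<l$.

Let $m$ be a minimal dot with $a<m\leq k$. Then $\bar m\in A$, because $R(a,m)\subseteq R(a,l)$. No monomial (M) involves $\xi_{\bar m}$: the other factor $\xi_i$ would have $i<m$, contradicting \eqref{e.west} and minimality. It follows that $a\bar m$ is a line, that $B_{\bar m}\supseteq A\setminus\{m\}$, and that $S_P$ vanishes on this line. By Lemma~\ref{l.hessian}, $m\in\{j,k\}$ and $m\notin B_{\bar m}$. So $\xi_m\xi_{\bar m}$ occurs in (Q), and $m$ is not negative. If $m=j$, then $m<\bar m$, which is impossible. Hence $m=k$ and $k_1<0<k_2$.

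By (Q), there are tight points $Q,Q'\in R(a,\bar a)$ such that $Q$ separates $k$ from $\bar k$ and $Q'$ does not. After reflecting $Q'$ if necessary, both $k$ and $\bar k$ are SE of $Q'$. None of $Q,\bar Q,Q'$ lies in $R(a,l)$. For $Q$ and $\bar Q$, this says $l_1<-|Q_1|$, so $Q$ separates $l$ from $\bar l$. For $Q'$, it says $l_2<Q'_2$, so both $l$ and $\bar l$ are SE of $Q'$. In particular $l<\bar a$, and $l\in A$ because $R(l,\bar a)\subseteq R(k,\bar a)$. Thus $\xi_l\xi_{\bar l}$ occurs in (Q).

Now $j=\bar l$ is not negative, and the plane spanned by $aj$ and $a\bar k$ lies in $F$. We have $\bar\jmath=l\in B_{\bar k}\setminus B_j$. By Lemma~\ref{l.rules}(3), either $k\in B_j$ or $kk$ is an edge. The first is excluded by the monomial $\xi_j\xi_k$, and the second by $k_2>0$. So there are no monomials (M).

Every $aj$ is therefore a line. We have $B_j=A\setminus\{\bar\jmath\}\neq A$ if $\xi_j\xi_{\bar\jmath}$ occurs in (Q), and $B_j=A$ otherwise. Suppose some $\xi_j\xi_{\bar\jmath}$ occurs, while $B_k=A$ for some $k$. Lemma~\ref{l.rules}(3) puts $t=\bar k\bar k$ in both $\Lambda_j$ and $\Lambda_{\bar\jmath}$. Then $\bar\jmath\in I(t)\subseteq B_j$, which is false. So if $F\neq\C^A$, then $\xi_k\xi_{\bar k}$ occurs for every $k\in A$. In particular $A=\bar A$, and no dot of $A$ is negative.

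Let $\varphi$ be a linear combination of the quadrics (Q), and lift it to an equation $f$ of $N$ of weight $2\ee_a$. Suppose $\xi_k\xi_{\bar k}$ is absent from $\varphi$. The only other monomial of this weight that could contribute to $df$ along the line $ak$ is $\xi_k^2x_{\bar k\bar k}$, and $\bar k\bar k$ is not an edge. By Lemma~\ref{l.hessian}, $\varphi$ vanishes on the span of $B_k$, so $\varphi=0$. Hence there is only one quadric up to scalars, and it is nondegenerate. Finally, $|A|\neq2$ because $Y$ is connected.
\end{proof}

If $N_0=0$, then $N=F$ is the quadric cone, which is model (IV) with $K=\{a\}$. So assume $N_0\neq0$. All the sets $B_j$ have the same size, and so do all the sets $\Lambda_j$.

\subsection{The rank of the bundle}

\begin{lemma}\label{l.rank}
Suppose $r\geq2$. If $F=\C^A$, then Theorem~\ref{t.cone} holds with model (III). Otherwise $r=2$ and $|A|=4$, the quadric defining $F$ vanishes on $N$, and the fibers of $\EE$ belong to one of its two rulings.
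\end{lemma}

\begin{proof}
First let $F=\C^A$, and put $c=|A|-r$. If $c=0$, then $N=N_0\times\C^A$, which is impossible. By Lemma~\ref{l.rules}(2), for each line $t=pq$ of degree zero, either $I(t)\subseteq\{p,q\}$ or $A\setminus I(t)\subseteq\{\bar p,\bar q\}$.

Suppose $c\geq2$. Then $t$ is never a loop, so Lemma~\ref{l.loops} applies, and $\mu=1$ in Lemma~\ref{l.rules}(2). If $I(t)=\{p,q\}$, take $k\in A\setminus I(t)$. Then $kp$ and $kq$ are edges, so $a,p,q,k$ span a $K_4$. Hence $A\setminus I(t)=\{\bar p,\bar q\}$ for every edge $t=pq$ of degree zero. For each $j\in I(t)$, Lemma~\ref{l.rules}(2) then gives edges $p\bar\jmath$ and $q\bar\jmath$. Take distinct $j,k\in I(t)$. Then $k\in I(p\bar\jmath)$, so by the same rule $\bar\jmath\bar k$ is an edge. Now $p,q,\bar\jmath,\bar k$ span a $K_4$, again a contradiction.

So $c=1$ and $|A|\geq3$. Let $E_0$ be the set of lines of degree zero. Any two of them lie in a common $\Lambda_j$, so $E_0\subseteq\tau_0(t)$ for each $t\in E_0$. The projection $N_0\to\C^{E_0}$ is finite, because its fiber over the origin contains no axis. Therefore $|E_0|=\dim N_0$ and $\tau_0(t)=E_0$. The projection is thus \'etale along each punctured axis, and the preimage of that axis is the axis itself. So it has degree one, and it is an isomorphism.

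It follows that $N$ is a hypersurface $\sum_jf_j\xi_j=0$ in $\C^{E_0}\times\C^A$, where the $f_j$ are functions on $\C^{E_0}$ vanishing at the origin. Each $\Lambda_j$ omits exactly one element $t_j$ of $E_0$, and each element of $E_0$ is omitted exactly once. Smoothness along the line $aj$ shows that the linear term of $f_j$ is a nonzero multiple of $x_{t_j}$. So the weight $\gamma=t_j+\ee_j$ is independent of $j$.

The norm of $\gamma$ is $1$ or $3$. If it is $3$, then $|A|=3$, $\gamma=\sum_{j\in A}\ee_j$, and $\Gamma$ is a $K_4$ without loops, contradicting Lemma~\ref{l.loops}. So $\gamma=\ee_b$ and $t_j=b\bar\jmath$ for some dot $b$. This is model (III).

Now let $F$ be a quadric cone, and let $t$ be a line of degree zero. Since $I(t)\subseteq B_j$ for $j\in I(t)$, the set $I(t)$ contains no pair $j,\bar\jmath$. For distinct $j,k\in I(t)$, Lemma~\ref{l.rules}(2) gives an edge $\mu t-\ee_j-\ee_k$ different from $t$. So exactly one of $j,k$ is an end of $t$. This forces $r=2$, say $I(t)=\{j,k\}$ and $t=jp$.

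Since $k$ is not an end of $t$, the same lemma gives $A\setminus\{j,k,\bar k\}\subseteq\{\bar\jmath,\bar p\}$. So $|A|=4$. Moreover $p\notin A$. Indeed, $p=j$ would make $t$ a loop at a dot of $A$, and $p=\bar k$ would make $\mu t-\ee_j-\ee_k$ such a loop. So $\Gamma$ has no loops, and every edge of degree zero is a line with exactly one end in $A$.

There cannot be edges $jp$ and $k\bar p$ with $j,k\in A$: we would have $a<j<\bar k$, making $jk$ an edge. Hence no nonconstant monomial of degree zero has its weight in the span of the $\ee_j$, $j\in A$. The lift to $N$ of the quadric defining $F$ therefore has no additional terms. So the fibers of $\EE$ are isotropic planes, and they lie in one ruling because $N_0\setminus0$ is connected.
\end{proof}

\subsection{The remaining models}
We are left with $r=1$ and with the ruled case of Lemma~\ref{l.rank}. Let $\widetilde N_0$ be the closure of the graph of the map from $N_0\setminus0$ to the Grassmannian defined by $\EE$. Let $\widetilde N$ be the total space of the tautological bundle over $\widetilde N_0$.

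A nonzero vector lies on a unique line, and a nonzero isotropic vector lies on a unique plane of the ruling. So in both cases the projectivization of the tautological bundle is $\PP N$. Hence $\widetilde N_0$ and $\widetilde N$ are smooth, and $\widetilde N\to N$ is proper and an isomorphism over $N\setminus0$. Let $Y'$ be the fiber of $\widetilde N_0$ over the origin. It is $Y$ if $r=1$, and $\PP^1$ in the ruled case. The conormal bundle of $Y'$ in $\widetilde N$ is
\[
 \VV=\VV_0\oplus\OO(1)^{\oplus r},
\]
where $\VV_0$ is its conormal bundle in $\widetilde N_0$.

The bundle $\VV_0$ is nonzero and globally generated. Its weights at the $T$-fixed point containing the direction $aj$ are the elements of $\Lambda_j$. By Lemma~\ref{l.rules}(1), the sets attached to different fixed points are disjoint. Split $\VV_0$ equivariantly on the invariant line in $Y'$ joining the points of $j$ and $k$. This gives a bijection
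\begin{equation}\label{e.transport}
 \Lambda_j\to\Lambda_k,\qquad t\mapsto t+\mu(\ee_k-\ee_j),
\end{equation}
where $\mu\geq1$ is the degree of the corresponding summand. The image has norm $2$ and is not $-t$. So the only possibilities are
\[
 jp\mapsto kp,\quad \bar kp\mapsto\bar\jmath p\quad(\mu=1);\qquad\quad
 jj\mapsto kk,\quad \bar k\bar k\mapsto\bar\jmath\bar\jmath\quad(\mu=2).
\]

\smallskip
\noindent{\it The bundle $\VV$ is a sum of copies of $\OO(1)$ and at most one $\OO(2)$.}
If $Y'=\PP^1$, this is now clear, because $jj$ and $\bar\jmath\bar\jmath$ cannot both be edges.

Suppose $\dim Y'\geq2$, so $r=1$. Apply \eqref{e.transport} for all $k\in B_j\setminus\{j\}$. We find that each $t\in\Lambda_j$ has the form $jp$ with $p\notin\bar A$, with one possible exception: $A=\{j,k,l\}$, these three dots are distinct up to sign, and $t=\bar k\bar l$.

At most one of the edges $jp\in\Lambda_j$ has $p\in A$. Indeed, suppose $jp$ and $jq$ are two such edges. If $p,q\neq j$, then \eqref{e.transport} puts $pq$ in both $\Lambda_p$ and $\Lambda_q$. If $q=j$, then $jp\mapsto pp\in\Lambda_p$. This leaves $jj\mapsto pj$, so that $jp\in\Lambda_j\cap\Lambda_p$. Both contradict disjointness.

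It follows that the elements of $\Lambda_j$ restrict to distinct characters of the subgroup of $T$ on which all $\ee_k$, $k\in A$, agree. This subgroup acts trivially on $Y'$, so it splits $\VV_0$ into line bundles. Their degrees are given by \eqref{e.transport}. Degree $2$ can occur only for $jj$, and hence not when $Y'$ is a quadric. The claim follows.

\smallskip
\noindent{\it The tangent cone.}
We have $H^1(Y',\Sym^i\VV)=0$ for all $i$. Since $N$ is normal, the theorem on formal functions shows that its completed local ring, filtered by order of vanishing along $Y'$, has associated graded ring
\[
 \bigoplus_{i\geq0}H^0(Y',\Sym^i\VV).
\]
This is a domain generated in degree one. So the filtration is the one by powers of the maximal ideal, and this ring is the coordinate ring of the tangent cone. In particular, the weights of $H^0(\VV)$ are the edges of $\Gamma$, each occurring once.

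When $r=1$, a summand $\OO(1)$ with weight $jp$ at $j$ contributes the column $(kp)_{k\in A}$. A summand $\OO(2)$ with weight $jj$ contributes the symmetric block on $A$. Over $Y'=\PP^1$, with fixed points labelled $j$ and $k$, the summands contribute columns $(jp,kp)$ or $(\bar kp,\bar\jmath p)$, or a symmetric block on $\{j,k\}$ or $\{\bar k,\bar\jmath\}$; this includes the ruled case.

So we obtain model (IV) if $Y'$ is a quadric of dimension at least two. We obtain model (I) or (II) if $Y'$ is a projective space, provided the exceptional edge $\bar k\bar l$ does not occur.

\smallskip
\noindent{\it The exceptional edge does not occur.}
Suppose it does, and write $\bar A=\{p,q,m\}$. The corresponding summand contributes the edges $pq$, $pm$, $qm$, and there are no loops at $p$, $q$, or $m$. Put $\eta_i=\sigma_{\bar\imath}\,x_{a\bar\imath}$ for $i\in\bar A$. The tangent cone satisfies a binomial equation involving $\eta_px_{pq}$ and $\eta_mx_{mq}$.

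Thus $\eta_px_{pq}$ occurs in one of the quadrics \eqref{e.minor} or \eqref{e.diff}. The ideal of the tangent cone is prime and contains no variable, so it contains no monomial. This rules out \eqref{e.minor}, whose other term would involve $x_{ap}$ or $x_{aq}$, neither of which is an edge. So the quadric is \eqref{e.diff}, with both terms present, and by the remark on signs in \S\ref{s.graph} it is a multiple of $\eta_px_{pq}+\eta_mx_{mq}$. Permuting $p,q,m$, we find that on the tangent cone
\[
 \begin{pmatrix}0&x_{pq}&x_{pm}\\ x_{pq}&0&x_{qm}\\ x_{pm}&x_{qm}&0\end{pmatrix}
 \begin{pmatrix}\eta_p\\ \eta_q\\ \eta_m\end{pmatrix}=0.
\]
The determinant is $2x_{pq}x_{pm}x_{qm}$, so the monomial $x_{pq}x_{pm}x_{qm}\eta_p$ lies in the ideal. This contradiction completes the proof of Theorem~\ref{t.cone}.\qed

\end{document}
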